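\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\real}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sph}{\mathbb S}
\newcommand{\F}{\mathbb F_2}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\indw}{Ind_w}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\hol}{Hol}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\jac}{Jac}

\begin{document}

\title[Index, genus and area of CMC surfaces]
{Lower bounds for the index of compact constant mean curvature surfaces in terms of genus and area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact constant mean curvature surface of genus $g\geq1$ in $\real^3$ or $\sph^3$. We show that its weak index is at least $g/3+1$, and that it also grows linearly with the Willmore energy. This follows from an estimate valid in every three-manifold. When the Ricci curvature is positive, that estimate says that the Morse index is at least $g/3$, and the constant $1/3$ is optimal. The main step is an extension of the Yang--Yau inequality to all eigenvalues.
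\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a surface immersed in a Riemannian three-manifold $\overline M$. Throughout, $M$ is compact, connected, without boundary, orientable and two-sided. We write $g$ for its genus, $|M|$ for its area, $N$ for a unit normal, $A$ for the shape operator and $H=\frac12\operatorname{tr}A$ for the mean curvature. If $H$ is constant, possibly zero, we call $M$ a \emph{CMC surface}. Its stability is governed by the quadratic form
\[
Q(u,u)=\int_M\|\nabla u\|^2-\big(\overline{\ric}(N)+\|A\|^2\big)u^2\,dM.
\]
The \emph{Morse index} $\ind(M)$ is the index of $Q$ on $C^\infty(M)$. The \emph{weak index} $\indw(M)$ is its index on the functions of zero mean, which correspond to volume preserving variations.

Surfaces of large genus are expected to have large index when the ambient curvature is nonnegative. Ros \cite{R} proved estimates of this kind for minimal surfaces in flat spaces, by testing $Q$ on the coordinates of harmonic $1$-forms. Savo \cite{Sa} did the same in spheres, and Ambrozio, Carlotto and Sharp \cite{ACS} in further spaces of positive curvature. For minimal surfaces of genus $g\ge2$ in $\sph^3$, Carlotto \cite{Car} has recently obtained $\ind(M)\geq 2g/3+5$.

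For CMC surfaces the method was developed by Cavalcante and de Oliveira \cite{CO}. They proved that
\begin{equation}\label{old}
\indw(M)\geq\frac{g}{3+c}
\end{equation}
in the space form $\bar M^3_c$, where $\bar M^3_0=\real^3$ and $\bar M^3_1=\sph^3$. Aiex and Hong \cite{AH} extended this to certain three-manifolds embedded in $\real^n$, with $g/n$ on the right-hand side. Seemungal and Sharp \cite{SS} proved an upper bound for the index which is linear in the genus and the Willmore energy, and conjectured a lower bound of the same order.

A second method goes back to Hersch \cite{He} and Yang and Yau \cite{YY}. It uses the coordinates of a holomorphic map to $\sph^2$, normalized so as to be orthogonal to the first eigenfunction. It needs no assumption on the form of the ambient space, but it has mainly served for stable or index one surfaces (see \cite{RR,R}). Caniato \cite{Can} has recently treated arbitrary index by means of maps to $\mathbb{CP}^n$. He proved that $g\leq8\ind(M)$ for minimal surfaces in positive Ricci curvature. He also observed that, by an example of Ros, the best constant lies between $3$ and $8$, and he asked for its value.

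In this paper we show that a holomorphic map to $\sph^2$ can be made orthogonal to any $k$ given functions, at the cost of degree $\lfloor(g+3k)/2\rfloor$. As a consequence we improve \eqref{old} in both space forms, we remove the restriction on the ambient space, and we find that the constant in Caniato's question is $3$.

The statements are collected in Section \ref{results}. Section \ref{prelim} recalls the formulas and the topological facts that we use. In Section \ref{test} we study the space of test maps, and Section \ref{proofs} contains the proofs of the theorems.

\section{Results}\label{results}

We begin with the setting of \eqref{old}.

\begin{theorem}\label{forms}
Let $M$ be a compact CMC surface of genus $g\geq1$ immersed in $\bar M^3_c$, $c\in\{0,1\}$. Then
\[
\indw(M)\ \geq\ \frac g3+\frac23\left\lfloor\frac{(H^2+c)|M|}{2\pi}\right\rfloor-1 .
\]
In particular, $\indw(M)\geq (g+5)/3$ in $\real^3$ and $\indw(M)\geq (g+3)/3$ in $\sph^3$.
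\end{theorem}

In a general ambient space, let $\{e_1,e_2\}$ be a local orthonormal frame of $TM$ and put
\[
\W=\int_M H^2+\tfrac14\big(\overline{\ric}(e_1)+\overline{\ric}(e_2)\big)\,dM .
\]
In $\bar M^3_c$ this is the Willmore energy $(H^2+c)|M|$.

\begin{theorem}\label{general}
Let $M$ be a compact CMC surface of genus $g$ immersed in any Riemannian three-manifold. Then
\begin{equation}\label{main}
3\ind(M)\ \geq\ g-2+2\left\lceil\frac{\W}{2\pi}\right\rceil .
\end{equation}
In particular, if $\overline{\ric}>0$, or if $\overline{\ric}\geq0$ and $H\neq0$, then
\begin{equation}\label{third}
\ind(M)\geq\frac g3 .
\end{equation}
\end{theorem}

The constant in \eqref{third} is optimal. Indeed, Ros constructed a minimal surface of genus three and index one in a metric of positive sectional curvature on $\mathbb{RP}^3$ (see \cite[\S1.1 and \S1.3]{Can}). This answers the question raised in \cite[\S1.3]{Can}.

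Both theorems come from an eigenvalue estimate. We use the nonnegative Laplacian $\Delta$.

\begin{theorem}\label{spectrum}
Let $M$ be a compact connected orientable Riemannian surface of genus $g$, let $V\in C^\infty(M)$, and let $\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of $\Delta-V$. Then for every integer $k\geq0$,
\begin{equation}\label{YYk}
\lambda_{k+1}|M|+\int_MV\,dM\ \leq\ 8\pi\left\lfloor\frac{g+3k}{2}\right\rfloor .
\end{equation}
The inequality is strict if $g\geq1$ and $V+\lambda_{k+1}$ has no zeros.
\end{theorem}

For $V=0$ and $k=1$ this is the Yang--Yau inequality \cite{YY}, in the form noted by El Soufi and Ilias \cite{EI}. For higher $k$, bounds that are linear in $k$, with larger constants, are due to Korevaar \cite{Ko}, Hassannezhad \cite{Ha} and Caniato \cite{Can}. For $g=0$ and $V=0$ the sharp bound $8\pi k$ is known \cite{KNPP}, and we do not recover it.

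The test functions are supplied by the following balancing theorem.

\begin{theorem}\label{balance}
Let $M$ be a compact connected Riemann surface of genus $g$ with a smooth area form, and let $\phi_1,\dots,\phi_k$ be integrable real functions on $M$. There is a holomorphic map $X:M\to\sph^2\subset\real^3$, possibly constant, such that
\[
\deg X\leq\left\lfloor\frac{g+3k}{2}\right\rfloor
\quad\text{and}\quad
\int_M\phi_\ell\,X\,dM=0,\quad 1\leq\ell\leq k .
\]
\end{theorem}

\begin{remark}
Suppose that $\overline{\ric}\geq0$, and let $\nu$ be the nullity of $Q$. Since $Q(1,1)\leq0$, we have $\ind(M)+\nu\geq1$. Hence \eqref{main} gives
\[
5(\ind(M)+\nu)\geq g+\W/\pi .
\]
For immersions without branch points, this is the lower bound conjectured in \cite{SS}.
\end{remark}

\begin{remark}
For the Jacobi operator of a CMC surface in $\bar M^3_c$, Theorem \ref{spectrum} and formula \eqref{gauss} below give
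\[
\lambda^J_{k+1}\leq-4(H^2+c)+\frac{4\pi(3k+2-g)}{|M|}.
\]
Thus about $g/3$ eigenvalues are at most $-4(H^2+c)$. The comparison theorem of \cite{CO} places about $g/(3+c)$ of them at or below $-2(H^2+c)$.
\end{remark}

\begin{remark}
The optimality of $1/3$ refers to the class of ambient spaces in \eqref{third}. We do not know the best coefficient of $g$ in $\real^3$ or $\sph^3$ themselves. In $\sph^3$, Theorem \ref{forms} raises it from $1/4$ to $1/3$. In $\real^3$ it remains $1/3$, and the gain over \eqref{old} lies in the other terms. For minimal surfaces in $\sph^3$, the bound of \cite{Car} is stronger than ours unless the area is large compared with the genus.
\end{remark}

\section{Preliminaries}\label{prelim}

\subsection{The Jacobi operator}

The Jacobi operator is $J=\Delta-V$, where $V=\overline{\ric}(N)+\|A\|^2$. The number of its negative eigenvalues is $\ind(M)$. Since the functions of zero mean form a subspace of codimension one,
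\begin{equation}\label{weak}
\indw(M)\geq\ind(M)-1 .
\end{equation}
Let $K$ be the Gauss curvature of $M$. The Gauss equation gives
\[
V=4H^2+\overline{\ric}(e_1)+\overline{\ric}(e_2)-2K,
\]
and so, by the Gauss--Bonnet theorem,
\begin{equation}\label{gauss}
\int_MV\,dM=8\pi(g-1)+4\W .
\end{equation}

\subsection{Holomorphic maps}

The metric and an orientation make $M$ a Riemann surface. We identify $\sph^2$ with $\C\cup\{\infty\}$ by stereographic projection, so that rotations are M\"obius transformations. A holomorphic map $X:M\to\sph^2\subset\real^3$ satisfies
\begin{equation}\label{energy}
\int_M\|\nabla X\|^2\,dM=8\pi\deg X,\qquad \Delta X=\|\nabla X\|^2X .
\end{equation}

\subsection{Topological tools}

All coefficients are in $\F=\mathbb Z/2$. Homology is singular homology. Cohomology is sheaf cohomology, which agrees with \v Cech cohomology on compact Hausdorff spaces and is homotopy invariant. We write $\widetilde H^*$ for reduced cohomology and $H_c^*$ for cohomology with compact supports. We use three standard facts; see \cite{Br} for the first two.

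\begin{itemize}
\item[(T1)] If $Z$ is closed in a locally compact Hausdorff space $Y$, there is an exact sequence
\[
H^i_c(Y\setminus Z)\to H_c^i(Y)\to H_c^i(Z)\to H^{i+1}_c(Y\setminus Z).
\]
Moreover, $H^i_c(\C\times Y)\cong H^{i-2}_c(Y)$.
\item[(T2)] (Alexander duality.) If $Z$ is closed in a manifold $U$ of real dimension $m$, then $H^i_c(Z)\cong H_{m-i}(U,U\setminus Z)$.
\item[(T3)] (Andreotti--Frankel \cite{AF}.) If $U$ is a Stein manifold of complex dimension $n$, then $H_q(U)=0$ for $q>n$.
\end{itemize}

The next lemma is the usual way of deriving Lefschetz theorems from (T3). Arguments of this kind are familiar in Brill--Noether theory (see \cite{FL}).

\begin{lemma}\label{stein}
Let $h:U\to T$ be a holomorphic map from a Stein manifold of dimension $n$ to a complex manifold of dimension $g$, and let $Z$ be a fibre of $h$. Then $H^i_c(Z)=0$ for $i<n-g$.
\end{lemma}

\begin{proof}
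If $B\subset T$ is a Stein open set, then $h^{-1}(B)$ is Stein or empty, because the graph of $h$ over it is a closed submanifold of $U\times B$. Take for $B$ a coordinate polydisc with coordinates $z_1,\dots,z_g$, centred at the point over which $Z$ lies, and put $U'=h^{-1}(B)$.

The set $U'\setminus Z$ is the union of the $g$ open sets $\{z_r\circ h\neq0\}$. Each intersection of these sets is the preimage of a product of discs and punctured discs, so by (T3) it has no homology above degree $n$. By the Mayer--Vietoris sequence and induction on the number of sets,
\[
H_q(U'\setminus Z)=0\quad\text{for } q>n+g-1.
\]
Also $H_q(U')=0$ for $q>n$. Hence $H_q(U',U'\setminus Z)=0$ for $q>n+g$. Now apply (T2) with $m=2n$.
\end{proof}

We also need a theorem of Borsuk--Ulam type, whose proof is the standard one from cohomological index theory \cite{FH}. Let $G=\{\pm1\}^2$ act on $\real^3$ by the rotations
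\[
(\epsilon,\epsilon')\cdot(x_1,x_2,x_3)=(\epsilon x_1,\epsilon'x_2,\epsilon\epsilon'x_3).
\]

\begin{lemma}\label{BU}
Let $k\geq1$, and let $Y$ be a nonempty compact metric space with a continuous $G$-action. If $\widetilde H^i(Y)=0$ for $i\leq3k-1$, then every continuous equivariant map $\Phi:Y\to(\real^3)^k$ has a zero.
\end{lemma}

\begin{proof}
Let $G$ act on $E=\sph^{3k}\times\sph^{3k}$ by the two antipodal maps, and let $B=E/G$. Then
\[
H^*(B)=\F[a,b]/(a^{3k+1},b^{3k+1}),\qquad \deg a=\deg b=1 .
\]
The vector bundle $\xi=(E\times(\real^3)^k)/G$ over $B$ is a sum of $3k$ line bundles. Its top Stiefel--Whitney class is
\[
w=\big(ab(a+b)\big)^k\neq0\quad\text{in } H^{3k}(B).
\]

Consider the fibre bundle $\pi:(E\times Y)/G\to B$, with fibre $Y$. In its Leray spectral sequence, $E_2^{p,0}=H^p(B)$ and $E_2^{p,q}=0$ for $1\leq q\leq3k-1$. So no nonzero differential arrives at $E^{3k,0}$, and $\pi^*w\neq0$.

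If $\Phi$ had no zero, then $\Phi/\|\Phi\|$ would lift $\pi$ to the sphere bundle of $\xi$. By the Gysin sequence, $w$ pulls back to zero on that sphere bundle. This would give $\pi^*w=0$, a contradiction.
\end{proof}

\section{Test functions based on coordinates of holomorphic maps}\label{test}

In this section $M$ is a compact connected Riemann surface of genus $g$. Let $\hol_j$ be the set of holomorphic maps $M\to\sph^2$ of degree $j$, and let
\[
\M_d=\hol_0\cup\hol_1\cup\dots\cup\hol_d .
\]
We give these sets the metric of $L^1(M,\real^3)$. The choice of topology matters. When a sequence of maps develops a bubble, its limit in $\M_d$ keeps no record of the point where this happened. Our aim is to show that $\M_d$ has no reduced cohomology in degrees up to $2d-g$.

\begin{lemma}\label{compact}
Every sequence $f_n\in\hol_j$ has a subsequence which converges, locally uniformly outside a finite set, to some $f\in\M_j$. If $\deg f=j$, the convergence is uniform on $M$. Consequently each $\M_d$ is compact, and on $\hol_j$ the $L^1$ topology is the topology of uniform convergence.
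\end{lemma}

\begin{proof}
The case $j=0$ is clear, so let $j\geq1$. After passing to a subsequence, the divisors $f_n^{-1}(0)$, $f_n^{-1}(1)$ and $f_n^{-1}(\infty)$ converge in the symmetric product $\sym^jM$. Let $S$ be the union of the supports of the three limits. By Montel's theorem, a further subsequence converges locally uniformly on $M\setminus S$ to a holomorphic map $f$.

If $f$ is not constant, Hurwitz's theorem shows that it takes each value at most $j$ times. By Picard's theorem it then extends to $M$, and the extension has degree at most $j$.

Suppose that $\deg f=j$, and choose a regular value $w\in\C\setminus f(S)$. For large $n$, all $j$ solutions of $f_n=w$ are close to those of $f=w$. Hence $1/(f_n-w)$ and $1/(f-w)$ are holomorphic on fixed small closed discs around the points of $S$. The maximum principle gives uniform convergence on these discs.

The last assertions follow, since almost everywhere convergence of maps into $\sph^2$ implies convergence in $L^1$.
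\end{proof}

In the next proof we describe based maps by their zeros and poles, as in Segal \cite{Se}.

\begin{lemma}\label{strata}
For $j\geq1$ we have $H^i_c(\hol_j)=0$ whenever $i<2j-g$.
\end{lemma}

\begin{proof}
Fix $p\in M$, and put
\[
M^*=M\setminus\{p\},\qquad Z=\{f\in\hol_j:f(p)=1\}.
\]
Since $M^*$ is a smooth affine curve, $\sym^jM^*\times\sym^jM^*$ is a smooth affine variety of dimension $2j$. The pairs $(D,D')$ having a common point form a hypersurface in it. Let $U$ be the complement of this hypersurface. The complement of a hypersurface in a smooth affine variety is affine, so $U$ is a Stein manifold of dimension $2j$.

Consider the Abel--Jacobi map
\[
h:U\to\jac(M),\qquad h(D,D')=[D-D'] .
\]
Its target has dimension $g$. By Abel's theorem, $f\mapsto(f^{-1}(0),f^{-1}(\infty))$ is a bijection from $Z$ onto $h^{-1}(0)$. It is continuous by Lemma \ref{compact} and Hurwitz's theorem.

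We check that its inverse is continuous. Let $f_n,f\in Z$, and suppose that the divisors of zeros and of poles of $f_n$ converge to those of $f$. Since the two limit divisors are disjoint, every point of $M$ has a neighbourhood on which, for all large $n$, the maps $f_n$ omit a fixed one of the values $0,\infty$. Near $p$ they omit both.

Let $\tilde f$ be the limit of a subsequence, as in Lemma \ref{compact}. Since $f_n(p)=1$, the maximum principle for $f_n$ and $1/f_n$ near $p$ shows that $\tilde f$ is neither of the constants $0,\infty$. So each exceptional point is surrounded by small circles on which $\tilde f\neq0,\infty$. The maximum principle for $f_n$ or $1/f_n$ gives uniform convergence inside these circles. Thus the subsequence converges uniformly on $M$. It follows that $\tilde f$ has the same zeros and poles as $f$, and that $\tilde f(p)=1$. Hence $\tilde f=f$, and $f_n\to f$.

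Therefore $Z$ is homeomorphic to $h^{-1}(0)$. Lemma \ref{stein} gives $H^i_c(Z)=0$ for $i<2j-g$.

Finally, the closed subset $\{f(p)=\infty\}$ of $\hol_j$ is homeomorphic to $Z$, by composition with a M\"obius transformation. Its complement is homeomorphic to $\C\times Z$, by the map $(w,f)\mapsto f+w-1$. The lemma now follows from (T1).
\end{proof}

\begin{lemma}\label{contract}
For every $d\geq0$ there is $d'>d$ such that the inclusion $\M_d\to\M_{d'}$ is homotopic to a constant map.
\end{lemma}

\begin{proof}
Choose a meromorphic function $\psi$ of degree greater than $d$, and let $d'=d+\deg\psi$. Define $F:\M_d\times[0,\infty]\to\M_{d'}$ by
\[
F(f,t)=f+t\psi ,
\]
where the right-hand side means the constant map $\infty$ if $f\equiv\infty$ or $t=\infty$. Then $F(\cdot,0)$ is the inclusion and $F(\cdot,\infty)$ is constant.

To prove that $F$ is continuous, let $(f_n,t_n)\to(f,t)$. It is enough to find a subsequence along which $F(f_n,t_n)\to F(f,t)$ almost everywhere. We may assume that $f_n\to f$ almost everywhere. If $t<\infty$ we are done, since $\psi$ is finite almost everywhere.

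Let $t=\infty$. We may assume that $0<t_n<\infty$. The maps $f_n/t_n$ lie in $\M_d$, so along a subsequence they converge almost everywhere to some $u\in\M_d$. Since $\deg\psi>d$, the map $u+\psi$ is not identically zero. It is therefore nonzero, possibly infinite, almost everywhere. Hence
\[
F(f_n,t_n)=t_n\Big(\frac{f_n}{t_n}+\psi\Big)\to\infty
\]
almost everywhere.
\end{proof}

\begin{proposition}\label{connected}
For every $d\geq0$ we have $\widetilde H^i(\M_d)=0$ whenever $i\leq2d-g$.
\end{proposition}

\begin{proof}
Let $i\leq2d-g$ and $j\geq d+1$. By Lemma \ref{compact}, $\M_{j-1}$ is a closed subset of the compact space $\M_j$, and its complement is $\hol_j$. So (T1) gives an exact sequence
\[
H^i(\M_j)\to H^i(\M_{j-1})\to H^{i+1}_c(\hol_j).
\]
Since $i+1\leq2d+1-g<2j-g$, the last group vanishes by Lemma \ref{strata}. Composing these surjections, we find that
\[
\widetilde H^i(\M_{d'})\to\widetilde H^i(\M_d)
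\]
is onto for every $d'>d$. For the $d'$ given by Lemma \ref{contract}, this map is zero.
\end{proof}

\section{Proofs of the theorems}\label{proofs}

\subsection{Proof of Theorem \ref{balance}}

If $k=0$, any constant map will do. Let $k\geq1$ and $d=\lfloor(g+3k)/2\rfloor$, so that $2d-g\geq3k-1$. The space $\M_d$ is nonempty and compact, and $\widetilde H^i(\M_d)=0$ for $i\leq3k-1$ by Proposition \ref{connected}. The group $G$ acts on $\M_d$ by rotating the target sphere. The map
\[
\Phi:\M_d\to(\real^3)^k,\qquad
\Phi(X)=\Big(\int_M\phi_1X\,dM,\dots,\int_M\phi_kX\,dM\Big)
\]
is equivariant, and it is continuous by dominated convergence. By Lemma \ref{BU} it has a zero. \qed

\subsection{Proof of Theorem \ref{spectrum}}

Let $\phi_1,\dots,\phi_k$ be orthonormal eigenfunctions of $\Delta-V$ for $\lambda_1,\dots,\lambda_k$. Let $X=(X_1,X_2,X_3)$ be the map given by Theorem \ref{balance}. Each $X_a$ is orthogonal to $\phi_1,\dots,\phi_k$, so
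\[
\lambda_{k+1}\int_MX_a^2\,dM\leq\int_M\|\nabla X_a\|^2-VX_a^2\,dM .
\]
Summing over $a$, and using $\|X\|=1$ and \eqref{energy}, we get
\[
\lambda_{k+1}|M|+\int_MV\,dM\leq8\pi\deg X\leq8\pi\left\lfloor\frac{g+3k}{2}\right\rfloor .
\]

If equality holds, then $(\Delta-V)X_a=\lambda_{k+1}X_a$ for each $a$. By \eqref{energy}, this gives $V+\lambda_{k+1}=\|\nabla X\|^2$. When $g\geq1$, the map $X$ is constant or has a branch point. In either case $V+\lambda_{k+1}$ has a zero. \qed

\subsection{Proof of Theorem \ref{general}}

Apply Theorem \ref{spectrum} to the Jacobi operator, with $k=\ind(M)$. Then $\lambda_{k+1}\geq0$. Writing $d=\lfloor(g+3k)/2\rfloor$ and using \eqref{gauss}, we obtain
\begin{equation}\label{key}
g-1+\frac{\W}{2\pi}\leq d .
\end{equation}
Since $d$ is an integer,
\[
g+3k\geq2d\geq2g-2+2\left\lceil\frac{\W}{2\pi}\right\rceil ,
\]
which is \eqref{main}. Under either curvature assumption we have $\W>0$, so $\lceil\W/2\pi\rceil\geq1$ and \eqref{third} follows. \qed

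\subsection{Proof of Theorem \ref{forms}}

In $\bar M^3_c$ we have
\[
V=\|A\|^2+2c\geq2(H^2+c)>0,
\]
because $\real^3$ contains no compact minimal surface. Take $k=\ind(M)$ again. Then $V+\lambda_{k+1}>0$, and since $g\geq1$, inequality \eqref{YYk} is strict. So \eqref{key} is strict as well, and therefore $d\geq g+\lfloor\W/2\pi\rfloor$. As $g+3k\geq2d$, we conclude that
\[
3\ind(M)\geq g+2\left\lfloor\frac{\W}{2\pi}\right\rfloor,\qquad \W=(H^2+c)|M| .
\]
Together with \eqref{weak}, this proves the first assertion.

It remains to bound $\W$ from below. By Li and Yau \cite{LY}, a compact immersed surface in $\real^3$ or $\sph^3$ which is not embedded has $\W\geq8\pi$.

In $\real^3$, Alexandrov's theorem \cite{Al} says that the only compact embedded CMC surfaces are the round spheres. Hence $M$ is not embedded, $\lfloor\W/2\pi\rfloor\geq4$, and
\[
\indw(M)\geq\frac{g+5}{3}.
\]

In $\sph^3$, Marques and Neves \cite{MN} proved that every compact embedded surface of positive genus has $\W\geq2\pi^2$. So, whether or not $M$ is embedded, $\lfloor\W/2\pi\rfloor\geq3$, and
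\[
\indw(M)\geq\frac{g+3}{3}.
\]
This completes the proof. \qed

\end{document}
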